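# Piatetski-Shapiro primes and prime pairs for almost every exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Piatetski-Shapiro prime number theorem for almost every exponent $c>1$, with a bound for the Hausdorff dimension of the exceptional set. The previous range, $1<c<2$, dates from 1975. For almost every $c>1$ we also count the primes $\lfloor p^c\rfloor$, prove a conjecture of Mauduit, and show that the Thue–Morse sequence is normal along $\lfloor n^c\rfloor$. For almost every $c>15/13$ we obtain the asymptotic number of $n$ for which $\lfloor n^c\rfloor$ and $\lfloor (n+1)^c\rfloor$ are both prime.

## 1. Introduction

Let $\pi_c(x)$ count the $n\le x$ with $\lfloor n^c\rfloor$ prime. It is conjectured that
$$\pi_c(x)\sim \frac{x}{c\log x}\tag{1}$$
for every non-integer $c>1$.

### Previous results

Piatetski-Shapiro [PS] proved (1) for $c<12/11$, and Rivat and Sargos [RS] for $c<2817/2426$. See [GGL1] for the latest improvement. No individual $c>6/5$ is known to satisfy (1). Leitmann and Wolke [LW] proved (1) for almost every $c\in(1,2)$. For almost every $c>1$, Deshouillers [D] proved that $\pi_c(x)\to\infty$. To my knowledge, (1) has remained open for almost every $c>2$.

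Let $\Pi_c(x)$ count the primes $p\le x$ with $\lfloor p^c\rfloor$ prime. Balog [Ba] showed that $\limsup \Pi_c(x)\,c\log^2x/x\ge1$ for almost every $c>1$. See [GGL2] for recent variants. The metric asymptotics of Harman and Rivat [HR] concern $c<2$.

Li and Pan [LP] found bounded blocks of consecutive terms $\lfloor n^c\rfloor$ containing many primes, for $c<9/8$.

Let $s_q$ be the base-$q$ digit sum. Mauduit [M, Conjecture 1] conjectured that $s_q(\lfloor n^c\rfloor)$ is equidistributed in residue classes for almost every $c>1$. This was known for almost every $c<2$; see [S]. The sequence $s_2(\lfloor n^c\rfloor)\bmod 2$ is known to be normal for $1<c<3/2$ [MS] and for $c=2$ [DMR].

### New results

**Theorem 1.** Let $f:\mathbb N\to\mathbb C$ satisfy $f(m)\ll_\varepsilon m^\varepsilon$. Let $C>1$ and $\rho=1/(16(C+3)^2)$. For all $c\in(1,C]$ outside a set of Hausdorff dimension at most $1-\rho/C$,
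$$\sum_{n\le x}f(\lfloor n^c\rfloor)=\int_1^xf(\lfloor y^c\rfloor)\,dy+O_{c,f}(x^{1-\rho/5}).$$
If $f(m)\ll(\log 2m)^{O(1)}$, then for the same $c$ and every $B$,
$$\sum_{n\le x}\Lambda(n)f(\lfloor n^c\rfloor)=\int_1^xf(\lfloor y^c\rfloor)\,dy+O_{c,f,B}\big(x(\log x)^{-B}\big).$$

**Corollary 2.** For almost every $c>1$,
$$\pi_c(x)\sim\frac{x}{c\log x},\qquad \Pi_c(x)\sim\frac{x}{c\log^2x},$$
and $s_q(\lfloor n^c\rfloor)$ is equidistributed modulo $r$ for all $q,r\ge2$. The exceptional set obeys the dimension bound of Theorem 1.

Indeed, the integral in Theorem 1 equals $c^{-1}\sum_{m\le x^c}f(m)m^{1/c-1}+O(x^\varepsilon)$. Take $f$ to be the indicator of the primes, and use the prime number theorem and partial summation. For the last assertion take $f(m)=e(js_q(m)/r)$ with $r\nmid j$. Its partial sums have a power saving because $|\sum_{0\le d<q}e(jd/r)|<q$.

**Theorem 3.** Fix an integer $h\ge1$.

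(a) For almost every $c>15/13$,
$$\#\{n\le x:\ \lfloor n^c\rfloor\text{ and }\lfloor(n+h)^c\rfloor\text{ are prime}\}\sim\frac{x}{c^2\log^2x}.$$

(b) For almost every $c>1$, the Liouville function satisfies
$$\sum_{n\le x}\lambda(\lfloor n^c\rfloor)\lambda(\lfloor(n+h)^c\rfloor)=o(x).$$

The constant $15/13$ comes only from what is known about primes in almost all short intervals.

**Theorem 4.** For almost every $c>1$, the sequence $s_2(\lfloor n^c\rfloor)\bmod2$ is normal.

These results are metric: they do not identify any particular new exponent.

### Method

In their work on multiplicative energy, Zhu and Zhang [ZZ] treat the exponent as the variable and take a logarithm to make the dependence on it linear. They combine van der Corput estimates with Borel–Cantelli over dyadic scales. Our argument shares these features but takes a second logarithm. Put
$$\ell(y)=\log\log y,\qquad a(y)=\ell(y)-\ell(N),\qquad X(v)=N^{e^v}.$$
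Then
$$y^c=X(u+a(y))\qquad\text{when }c=e^u.\tag{2}$$
A sum over $n$ thus becomes a convolution in $u$, and Theorem 1 follows from Plancherel's theorem.

Theorem 3 needs a bilinear smoothing estimate (Proposition 9), which we prove by induction on bandwidth. The proof uses Bergelson's PET induction [Be] and the degree lowering of Peluse and Prendiville [PP].

### Notation

We write $e(t)=e^{2\pi it}$. The parameter $N$ is a large power of $2$, $I$ is a subinterval of $(N,2N]$, and $\kappa_w$ is the uniform probability measure on $[0,w]$. For $k\ge1$,
$$\ell^{(k)}(y)\sim(-1)^{k-1}(k-1)!\,y^{-k}/\log y.\tag{3}$$
If $G$ has total variation $\operatorname{Var}G$, on $\mathbb R$ or on $\mathbb T=\mathbb R/\mathbb Z$, then
$$\|G(\cdot+s)-G\|_1\le|s|\operatorname{Var}G,\qquad \|\widehat G\,1_{|t|>T}\|_2^2\ll\frac{\|G\|_\infty\operatorname{Var}G}{T}.\tag{4}$$
The second bound follows from the first by Plancherel and averaging over $|s|\le1/T$.

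## 2. Proof of Theorem 1

**Lemma 5.** Let $B\ge2$ and $1\le Y\le M^B$. Suppose that $\phi$ is real and $|\phi^{(k)}|\asymp YM^{-k}$ for $2\le k\le B+2$ on an interval $J$ of length at most $M$. Then
$$\sum_{n\in J}e(\phi(n))\ll MY^{-1/2}+M^{1-1/(B+2)^2}.$$

*Proof.* If $Y\le M$, use the second derivative test. Otherwise write $Y=M^\tau$ and take $k=\lceil\tau\rceil+1$. Heath-Brown's estimate [HB, Theorem 1] bounds the sum by
$$M^{1+\varepsilon}\Big((YM^{-k})^{\frac1{k(k-1)}}+M^{-\frac1{k(k-1)}}+Y^{-\frac2{k^2(k-1)}}\Big).$$
The bracket is $O(M^{-1/(k(k-1))})$ if $k\ge4$ and $O(M^{-1/9})$ if $k=3$. Since $k<B+2$, the lemma follows. ∎

**Lemma 6.** Let $\nu=1$ or $\nu=\Lambda$. For $N^{1/4}\le|t|\le N^{C+1}$,
$$\sum_{n\in I}\nu(n)e(t\ell(n))\ll N^{1-\rho}.$$

*Proof.* For $\nu=1$, apply (3) and Lemma 5 with $Y=|t|/\log N$ and $B=2C+3$.

For $\nu=\Lambda$, use Vaughan's identity with both cutoffs $N^{1/10}$, losing a factor $N^{o(1)}$. In the Type I sums the smooth variable has size at least $N^{4/5}$, and the same application of Lemma 5 suffices. The Type II sums are
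$$S=\sum_{k\sim K,\ m\sim M,\ km\in I}\alpha_k\beta_m\,e(t\ell(km)),$$
with $|\alpha_k|,|\beta_m|\le1$, $KM\asymp N$ and $N^{1/10}\ll K\le M$. Cauchy–Schwarz gives
$$|S|^2\ll M\sum_{k,k'}\Big|\sum_m e\Big(t\int_{\log k'}^{\log k}\frac{ds}{s+\log m}\Big)\Big|,$$
where $m$ runs over an interval.

Pairs with $|k-k'|\le KN^{-1/8}$ contribute $O(N^{2-1/10})$. The $j$-th derivative in $m$ of the integrand is asymptotic to $(-1)^j(j-1)!\,m^{-j}/\log^2N$. For the other pairs, Lemma 5 therefore applies with $B=2C+3$ and
$$Y=|t\log(k/k')|/\log^2N\ge N^{1/8-o(1)}.$$
As $M\gg N^{1/2}$, we get $S\ll N^{1-1/(4(2C+5)^2)}$, which saves more than $N^\rho$. ∎

*Proof of Theorem 1.* We may assume $f\ge0$. Put $\eta=\rho/4$ and $\tau=N^{-1/3}$. On $[1,(4N)^C]$ choose continuous piecewise linear functions
$$0\le f^-(x)\le f(\lfloor x\rfloor)\le f^+(x)$$
by interpolating each jump over an interval of length $N^{-\eta}$. For $1\le c\le C$ we then have
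$$\int_I(f^+-f^-)(y^c)\,dy\ll N^{1-\eta+o(1)}.\tag{5}$$
For $g=f^\pm$ and $\nu\in\{1,\Lambda\}$, set
$$S(u)=\sum_{n\in I}\nu(n)g(n^{e^u}),\qquad R=S-S*\kappa_\tau.$$

*Mean square.* Let $G(v)=g(X(v))$ on $[-\tau,\log C+a(2N)]$, and let $G=0$ elsewhere. Then $\|G\|_\infty\le N^{o(1)}$ and $\operatorname{Var}G\le N^{C+o(1)}$. By (2), on $[0,\log C]$ the function $R$ is obtained from $G$ by the Fourier multiplier
$$(1-\widehat{\kappa_\tau}(t))\sum_{n\in I}\nu(n)e(ta(n)).$$
This is $O(N^{11/12})$ for $|t|\le N^{1/4}$. It is $O(N^{1-\rho})$ for $N^{1/4}\le|t|\le N^{C+1}$, by Lemma 6. For larger $t$ we use the bound $O(N)$ together with (4). Plancherel gives
$$\int_0^{\log C}|R(u)|^2du\ll N^{2-2\rho+o(1)}.$$

*The exceptional set.* On $[0,\log C]$, $R$ has Lipschitz constant at most $N^{1+C+\eta+o(1)}$. So every point with $|R|>N^{1-\eta}$ lies in an interval of length $N^{-C-2\eta-o(1)}$ on which $|R|>N^{1-\eta}/2$. By the mean square bound, these points are covered by $N^{C+4\eta-2\rho+o(1)}$ intervals of length $N^{-C-2\eta}$.

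Take the union over $g$, over $\nu$, and over $I=(N,x]$ with $x$ in a grid of $O(N^\eta)$ points of spacing at most $N^{1-\eta}$. This uses $N^{C-3\eta+o(1)}$ intervals. The set of $u$ lying in these unions for infinitely many dyadic $N$ therefore has dimension at most
$$\frac{C-3\eta}{C+2\eta}\le1-\frac\rho C.$$

*The main term.* Define $H_y$ by $y+H_y=y^{e^\tau}$, so that $H_y=\tau y\log y\,(1+O(\tau\log N))$. A change of variable gives
$$S*\kappa_\tau(u)=\int g(y^c)\,\Big(\frac1{\tau y\log y}\sum_{n\in I\cap[y,y+H_y]}\nu(n)\Big)\,dy.$$
The $y$ within $O(N^{2/3}\log N)$ of an endpoint of $I$ contribute $O(N^{2/3+o(1)})$. For other $y\notin I$ the bracket vanishes. For other $y\in I$ it is $1+O(N^{-1/4})$ if $\nu=1$. If $\nu=\Lambda$ it is $1+O_B((\log N)^{-B})$, by the prime number theorem in intervals of this length (see [GM]).

Now use (5). Moving $x$ to a grid point costs $O(N^{1-\eta+o(1)})$. Summing over dyadic $N$ proves the theorem. ∎

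## 3. Local uniformity norms

### Conventions

From now on functions are defined on $\mathbb T$ and may depend on $N$. Exponents are fixed.

A quantity is **negligible** if it is $O(N^{-\delta})$ for some fixed $\delta>0$. It is **large** if its modulus is at least $N^{-o(1)}$. A non-negligible quantity is large along a subsequence, and we pass to subsequences freely. If a quantity is negligible for all data obeying given bounds, then it is uniformly negligible, as one sees by choosing nearly the worst data for each $N$.

A function $G$ has **order** $\beta$ if $\|G\|_\infty\ll1$ and $\operatorname{Var}G\le N^{\beta+o(1)}$. Order is preserved by translation, by conjugation, by products of boundedly many factors, and by convolution with measures of bounded mass. By (4), a factor of order $\beta$ in an integral of bounded functions may be shifted by $O(N^{-\beta-\varepsilon})$ at negligible cost.

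Let $\mathcal C$ denote conjugation. Put $\Delta_xF(u)=F(u+x)\overline{F(u)}$, and iterate this when $x$ is a vector. Write $\Sigma z$ for the sum of the coordinates of $z$. For vectors $z^0,z^1$ and $\omega\in\{0,1\}^s$, put $z^\omega=(z_j^{\omega_j})_j$.

Repeated Cauchy–Schwarz gives the *box inequality*: if each $b_j$ is bounded and independent of $z_j$, then
$$\Big|\mathbb E_z\,Z(z)\prod_{j\le s}b_j(z)\Big|^{2^s}\ll\mathbb E_{z^0,z^1}\prod_\omega\mathcal C^{|\omega|}Z(z^\omega).\tag{6}$$

Define
$$U_{s,w}(F)=\int_{\mathbb T}\mathbb E_{z^0,z^1\in[0,w]^s}\prod_\omega\mathcal C^{|\omega|}F(u+\Sigma z^\omega)\,du.$$
Thus $U_{1,w}(F)=\|F*\kappa_w\|_2^2$. For $s\ge2$, multiplying $F$ by a character does not change $U_{s,w}(F)$.

Let $\mathcal W_Q$ be the partition of $\mathbb T$ into $Q$ equal intervals. For $s\ge2$, small $w$ and $Q=\lceil1/w\rceil$,
$$U_{s,w}(F)\ll Q^s\sum_{W\in\mathcal W_Q}\|F1_W\|_{U^s(\mathbb R)}^{2^s},\tag{7}$$
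where $U^s(\mathbb R)$ is the usual Gowers norm. To see this, write the left side as
$$w^{-s}\iint\prod_j(1-|x_j|/w)_+\,\Delta_xF(u)\,dx\,du.$$
The weight is an average of characters in $x$, which can be absorbed as modulations of the $2^s$ factors. Split each factor along $\mathcal W_Q$. Only intervals within $O(w)$ of each other interact, so the Gowers–Cauchy–Schwarz inequality gives (7).

### Differencing

**Lemma 7.** Let $M\ge N^{1/2}$, let $J$ be an interval of length at most $M$, and let $G,Z_m$ be bounded. Suppose $M^{-1}\sum_{m\in J}\int GZ_m$ is large. Given boundedly many real numbers, there is an integer $|k|\le M$, at distance at least $MN^{-o(1)}$ from all of them, such that
$$M^{-1}\sum_{m\in J\cap(J-k)}\int Z_{m+k}\overline{Z_m}$$
is large.

*Proof.* By Cauchy–Schwarz, the displayed expression is large on average over $|k|\le M$. It is bounded, so it is large for $MN^{-o(1)}$ values of $k$. ∎

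**Lemma 8.** Let $0<\gamma_1\le\gamma_2<\gamma$, $\beta<\gamma_1+1/2$ and $M\ge N^{1/2}$. Let $g_0,\dots,g_r$ have order $\beta$, where $r\ge1$. Let $p_0,\dots,p_r$ be real polynomials of bounded degree satisfying:

$(*)$ each $p_i-p_j$ with $i\ne j$ is nonconstant, and its leading coefficient has modulus between $N^{-\gamma_2-o(1)}$ and $N^{-\gamma_1+o(1)}$.

Suppose that, for some interval $J\subset[0,M]$,
$$M^{-1}\sum_{m\in J}\int\prod_ig_i(u+p_i(m/M))\,du$$
is large. Then $U_{s,N^{-\gamma}}(g_0)$ is large for some $s\ge2$.

*Proof.* Let $d=\max_i\deg(p_0-p_i)$, which is also the largest degree of any difference. Call a member $q$ of the family a *pivot* if $\deg(p_0-q)=d$. The *type* of a family with pivot $q$ is $(\dots,w_2,w_1)$, where $w_j$ counts the distinct leading coefficients of the $p_i-q$ of degree $j$. Types are well ordered lexicographically, starting from the highest degree. Along a subsequence, the type does not depend on $N$.

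Suppose $d\ge2$. Translate $u$ so that the pivot is $0$. Apply Lemma 7 to remove its function, and put $\eta=k/M$. The new family consists of $p(y)$ and $p(y+\eta)$ for each $p\ne0$ in the old one. When $p$ is linear, merge the two copies into a single function of order $\beta$. Since $p_0$ is not linear, it still carries $g_0$ or $\overline{g_0}$.

To check $(*)$, write
$$p(y+\eta)-\tilde p(y)=(p-\tilde p)(y)+\big(p(y+\eta)-p(y)\big).$$
For nonlinear $p$, the last bracket is nonconstant and has leading coefficient $\eta\deg(p)\operatorname{lc}(p)$. The two leading terms can cancel for at most one value of $\eta$. Lemma 7 lets us keep $\eta$ at distance $N^{-o(1)}$ from all these values and from $0$. Then $(*)$ persists.

The type can now be lowered. If all the old nonzero polynomials have degree $d$ and the same leading coefficient, then all new differences have degree less than $d$, and any pivot will do. Otherwise choose an old nonzero polynomial of least degree $d_0$, taking its leading coefficient different from that of $p_0$ if $d_0=d$. It is a pivot of the new family. This choice lowers $w_{d_0}$ by one and leaves $w_j$ unchanged for $j>d_0$.

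After finitely many steps we reach $d=1$. Relabelling and translating, we may assume $p_0=0$ and $p_i(y)=\alpha_iy$ for $1\le i\le r$. The integral over $u$ is Lipschitz in $y$ with constant $N^{\beta-\gamma_1+o(1)}$. So the sum over $m$ may be replaced by an integral over $y\in J/M$.

For $z\in[0,N^{-\gamma}]^{r+1}$ substitute
$$u\mapsto u+\Sigma z,\qquad y\mapsto y-\sum_{i\le r}z_i/\alpha_i.$$
The range of $y$ moves negligibly, since $\gamma>\gamma_2$. For $i\ge1$, the factor $g_i$ is now independent of $z_i$. Average over $z$ and apply (6). ∎

## 4. Bilinear smoothing

Fix $h\ge1$ and $A\ge2$. Define
$$D(u)=D_{G_1,G_2}(u)=\frac1N\sum_{n\in I}G_1(u+a(n))\,G_2(u+a(n+h)).$$

**Proposition 9.** If $G_1,G_2$ have order $A$, then $\|D-D*\kappa_{N^{-\sigma}}\|_2$ is negligible for every fixed $\sigma>0$.

Throughout this section $G_1,G_2$ have order $A$. Put $T(F)=T(F,G_1,G_2)=\int FD$.

Call $F$ **oscillating** if $\|F*\kappa_{N^{-\sigma}}\|_2$ is negligible for some fixed $\sigma\in(0,1)$. Say that $F$ has **width** $\beta$ if $F(u)=e(\xi u)g(u)$, where $\xi$ is an integer with $\xi\ll N^{A+1}$ and $g$ has order $\beta$. We shall prove the following statement for increasing $\beta$.

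> **H($\beta$).** $T(F,G_1,G_2)$ is negligible for all $G_1,G_2$ of order $A$ and all oscillating $F$ of width $\beta$.

### 4.1 The multiplier

Put $b(y)=a(y+h)-a(y)$ and
$$m(j,t)=\frac1N\sum_{n\in I}e(tb(n)-ja(n)).$$
Then
$$\widehat D(-j)=\sum_{t\in\mathbb Z}\widehat{G_1}(-j-t)\,\widehat{G_2}(t)\,m(j,t).\tag{8}$$
By (4), the terms with $|t|>N^{A+1}$ contribute $O(N^{-1/2+o(1)})$.

**Lemma 10.** Fix $\varepsilon,B>0$. Then $m(j,t)$ is negligible for real $j,t$ with $N^\varepsilon\le|j|+|t|/N\le N^B$.

*Proof.* Put $\phi=tb-ja$ and $Y=(|j|+|t|/N)/\log N$. Take $k=2$ if $Y\le N^{3/2}$. Otherwise take $k\ge3$ with $N^{-3/2}\le YN^{-k}\le N^{-1/2}$.

We have $\phi^{(k)}=a^{(k)}(tr_k-j)$, where $r_k=b^{(k)}/a^{(k)}$. By (3), $r_k\sim-kh/y$ and $r_k'\sim kh/y^2$. Hence, for $0<\eta<1$, outside an interval of length $O(\eta N)$,
$$\eta YN^{-k}\ll|\phi^{(k)}|\ll YN^{-k}.$$
When $\mu\le|\phi^{(k)}|\le\alpha\mu$ on an interval of length at most $N$, van der Corput's bound [HB, (1)] for the sum is
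$$O\big(\alpha N\mu^{1/(2^k-2)}+N^{1-2^{2-k}}\mu^{-1/(2^k-2)}\big).$$
It gives $m(j,t)\ll\eta+\eta^{-1}N^{-\delta}$ for some $\delta>0$. Take $\eta=N^{-\delta/2}$. ∎

### 4.2 The base case

**Lemma 11.** H($\beta_0$) holds for some $\beta_0>0$.

*Proof.* Choose $\delta_0\in(0,1/4)$ such that $m(j,t)\ll N^{-\delta_0}$ whenever $N^{1/4}\le|j|+|t|/N\le N^{A+2}$. Put $\beta_0=\delta_0/3$. Let $F=e(\xi\cdot)g$ have width $\beta_0$ and be oscillating with parameter $\sigma$. Suppose $T(F)$ is large.

Replace $g$ by its Fejér mean of degree $\lfloor N^{2\beta_0}\rfloor$, at negligible cost. Then $F$ has $O(N^{2\beta_0})$ nonzero Fourier coefficients. If $|\xi|>2N^{1/4}$, then (8) makes $T(F)$ negligible. So $|\xi|\le2N^{1/4}$, and $F'\ll N^{1/4}$ by Bernstein's inequality.

Write
$$T(F)=\int G_1(v)\,\frac1N\sum_{n\in I}F(v-a(n))\,G_2(v+b(n))\,dv.$$
Let $Q=\lceil N^{1/2}\rceil$. For $v\in W\in\mathcal W_Q$, replace $v$ inside $F$ by the left endpoint $v_W$, and replace $G_2$ by $G_21_W$. The total error is $O(N^{-1/4})$. On each $W$ we now have a convolution operator with multiplier $S(v_W,t)$, where
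$$S(v,t)=\frac1N\sum_{n\in I}F(v-a(n))\,e(tb(n)).$$

Apply Plancherel on $\mathbb R$. Frequencies $|t|>N^{A+1}$ contribute negligibly by (4). For $N^{5/4}\le|t|\le N^{A+1}$, expanding $F$ shows that $S(v,t)\ll N^{-\beta_0}$. Hence, for $QN^{-o(1)}$ of the points $v=v_W$, there is $|t_v|\le N^{5/4}$ with $S(v,t_v)$ large.

For such $t_v$ the summand has derivative $O(N^{-3/4})$ in $n$, so the sum may be replaced by an integral. Thus $\int F\psi_v$ is large, where
$$\psi_v(u)=\Omega(v-u)\,e(t_v\mathfrak b(v-u)).$$
Here $\mathfrak b(a(y))=b(y)$, and $\Omega(a(y))=N^{-1}y\log y$ for $y\in I$, with $\Omega=0$ elsewhere.

We have $\operatorname{Var}\psi_v\ll(1+|t_v|/N)\log N$. If $|t_v|\le N^{1+\sigma/2}$, then (4) allows us to replace $F$ by $F*\kappa_{N^{-\sigma}}$ in $\int F\psi_v$, which makes it negligible. Hence $|t_v|>N^{1+\sigma/2}$.

Select $L=\lfloor N^{\sigma/6}\rfloor$ of these points $v$, with mutual distances at least $N^{-o(1)}/L$. We claim that for distinct selected points,
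$$|\langle\psi_v,\psi_{v'}\rangle|\le N^{o(1)}/L.\tag{9}$$
Direct calculation gives
$$\mathfrak b'(a(y))=\frac{y\log y}{(y+h)\log(y+h)}-1=-\frac hy\Big(1+\frac1{\log y}\Big)(1+O(1/y)).$$
This expansion may be differentiated, using $d/da=y\log y\,d/dy$. So on $a(I)$ the function $\mathfrak b'$ is monotone, $|\mathfrak b'|\asymp1/N$, and $(\log|\mathfrak b'|)''\sim-\log N$.

On the common support of $\psi_v$ and $\psi_{v'}$, the ratio $R(u)=\mathfrak b'(v-u)/\mathfrak b'(v'-u)$ is therefore monotone, with $|R'|\gg|v-v'|$. The phase in (9) has derivative
$$-\mathfrak b'(v'-u)\,(t_vR(u)-t_{v'}).$$
Outside an interval of length $O(1/L)$, this has modulus at least $N^{\sigma/2-o(1)}/L^2\ge LN^{-o(1)}$. Both of its factors and the amplitude are monotone, so integration by parts gives (9).

Bombieri's form of Bessel's inequality now yields
$$LN^{-o(1)}\le\sum_v\Big|\int F\psi_v\Big|^2\le\|F\|_2^2\,\max_v\sum_{v'}|\langle\psi_v,\psi_{v'}\rangle|\le N^{o(1)},$$
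a contradiction. ∎

### 4.3 Control by a local norm

The scale in the next lemma depends on the width of $F$ and not on $A$.

**Lemma 12.** For every $\beta_*>0$ there are $0<\gamma<\beta_*<\beta$ with the following property. If $F$ has width $\beta$ and $T(F)$ is large, then $U_{s,N^{-\gamma}}(F)$ is large for some $s\ge2$.

*Proof.* Choose an integer $d\ge1$ such that $\vartheta=\beta_*/(d+3/2)\le1/2$. Put
$$\gamma=(d+\tfrac54)\vartheta,\qquad\beta=(d+\tfrac74)\vartheta,\qquad M=N^{1-\vartheta}.$$
By pigeonholing, there is an interval $J$ of length at most $M$ such that
$$M^{-1}\sum_{n\in J}\int P_i(v,n)\,G(v)\,\tilde G(v+b_i(n))\,dv\tag{10}$$
is large, where $i=0$, $P_0=F(v-a(n))$, $b_0=b$ and $(G,\tilde G)=(G_1,G_2)$.

Apply Lemma 7 to remove $G$, with shift $k_{i+1}$, and translate $v$ by $-b_i(n)$. We obtain a large expression of the form (10), with $G$ replaced by $\overline{\tilde G}$ and
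$$P_{i+1}(v,n)=P_i(v-b_i(n),\,n+k_{i+1})\,\overline{P_i(v-b_i(n),\,n)},$$
$$b_{i+1}(n)=b_i(n+k_{i+1})-b_i(n).$$
Choose the shifts so that all their subset sums are at least $MN^{-o(1)}$ apart.

We have $b_i\ll N^{-1-i\vartheta}$. Once $1+i\vartheta>A$, we may replace $b_i$ by $0$ and $(G,\tilde G)$ by $(G\tilde G,1)$. Then perform $R$ further steps, where $R\vartheta>A+1$. The functions $G,\tilde G$ disappear, and
$$M^{-1}\sum_{n\in J'}\int\prod_\omega\mathcal C^{|\omega|}F(v+q_\omega(n))\,dv$$
is large. Here $q_\omega(n)=-a(n+\omega\cdot k)+r_\omega(n)$, and $r_\omega$ is a bounded integer combination of translates of $b$. In particular $r_\omega^{(j)}\ll N^{-1-j}$.

Write $F=e(\xi\cdot)g$. The characters contribute $e(\xi\sum_\omega(-1)^{|\omega|}q_\omega(n))$. Because of the last $R$ steps, this alternating sum is an $R$-fold difference, with steps at most $M$, of a function whose $R$-th derivative is $O(N^{-R})$. It is therefore $O(N^{-R\vartheta})$, and we may replace $F$ by $g$.

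For $\omega\ne\omega'$, (3) and the separation of the subset sums give
$$|(q_\omega-q_{\omega'})^{(j)}|=N^{-\vartheta-j+o(1)}.$$
Translate $v$ by $-q_0(n)$. Expand each $q_\omega-q_0$ to degree $d$ in $(n-n_0)/M$, where $n_0$ is the first integer of $J'$. The error is $O(N^{-(d+2)\vartheta+o(1)})$, which is harmless for functions of order $\beta$. All differences of the resulting polynomials have degree $d$ and leading coefficient of modulus $N^{-(d+1)\vartheta+o(1)}$. Apply Lemma 8 with $\gamma_1=\gamma_2=(d+1)\vartheta$. ∎

### 4.4 Piecewise characters

**Lemma 13.** Assume H($\gamma$), where $0<\gamma\le A$. Let $Q=\lceil N^\gamma\rceil$ and $\varepsilon>0$. Suppose that $\chi(u)=c_We(\phi_Wu)$ on each $W\in\mathcal W_Q$, with $|c_W|\le1$ and $\phi_W\in\mathbb Z$. Suppose also that $N^\varepsilon Q<|\phi_W|\ll N^{A+1}$ whenever $c_W\ne0$. Then $T(\chi)$ is negligible.

*Proof.* Let $E_j$ be the union of the $W$ with $c_W\ne0$ and $jQ\le\phi_W<(j+1)Q$. The function $\chi1_{E_j}$ has width $\gamma$, with $\xi=jQ$. Its integral over any subinterval of a $W$ is $O(N^{-\varepsilon}/Q)$, so it is oscillating. By H($\gamma$), there is $\delta\in(0,1)$ such that $T(\chi1_{E_j})\ll N^{-\delta}$ uniformly in $j$.

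There are at most $N^{\delta/2}$ sets $E_j$ of measure exceeding $N^{-\delta/2}$, and we discard them. So assume $|E_j|\le N^{-\delta/2}$ for all $j$.

Put $\sigma=\delta/8$ and $w=N^{-\sigma}/Q$. Average the integral defining $T$ over shifts of $u$ in $[0,w]$ and apply Cauchy–Schwarz:
$$|T(\chi)|^2\le\mathbb E_{s,s'\in[0,w]}\,T(\Delta_{s-s'}\chi,\Delta_{s-s'}G_1,\Delta_{s-s'}G_2).\tag{11}$$
Outside a set of measure $O(N^{-\sigma})$, $\Delta_{s-s'}\chi$ equals the step function $\psi_{s-s'}$ with value $|c_W|^2e((s-s')\phi_W)$ on $W$. This step function has order $\gamma$. Writing $\phi(u)=\phi_W$ on $W$, we have
$$\mathbb E_{s,s'}\|\psi_{s-s'}*\kappa_{N^{-\sigma}}\|_2^2\ll N^\sigma\iint_{(\operatorname{supp}\chi)^2}\min\Big(1,\frac1{w^2|\phi(u)-\phi(u')|^2}\Big)du\,du'.$$
Summing over the sets $E_j$ containing $u'$ bounds this by $O(N^{2\sigma-\delta/2})=O(N^{-\delta/4})$.

Thus $\psi_{s-s'}$ is oscillating, with uniform bounds, for all but a negligible proportion of pairs $(s,s')$. A second use of H($\gamma$) shows that (11) is negligible. ∎

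### 4.5 Degree lowering

**Lemma 14.** Assume H($\gamma$), where $0<\gamma\le A$. Let $\Phi=D*K$, where $K$ is a complex measure of bounded mass. Let $r\ge0$, $\varepsilon>0$, $w=N^{-\gamma}$ and $w'=N^{-2\varepsilon}w$. If $U_{r+2,w}(\Phi)$ is large, then so is $U_{r+1,w'}(\Phi)$.

*Proof.* Let $Q=\lceil1/w\rceil$, and let $x$ be uniform on $[-w,w]^r$. By (7) and the identity $\|G\|_{U^2}=\|\widehat G\|_4$,
$$U_{r+2,w}(\Phi)\ll\mathbb E_x\,U_{2,w}(\Delta_x\Phi)\ll\mathbb E_x\sum_{W\in\mathcal W_Q}\sup_\phi\Big|\int_W\Delta_x\Phi(u)\,e(\phi u)\,du\Big|.$$
Since $\Phi$ has order $A$, frequencies $|\phi|>N^{A+1}$ contribute negligibly. Rounding $\phi$ to an integer costs $O(1/Q)$ in total.

So there is a set $\mathcal G$ of pairs $(W,x)$, of large probability, and there are integers $\phi_W(x)\ll N^{A+1}$, such that on $\mathcal G$
$$\Big|\int_W\Delta_x\Phi(u)\,e(\phi_W(x)u)\,du\Big|\ge N^{-o(1)}/Q.\tag{12}$$
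For $(W,x)\in\mathcal G$, let $\chi_x(u)$ on $W$ be $e(\phi_W(x)u)$ times the unimodular constant that makes this integral positive. Off $\mathcal G$ put $\chi_x=0$ and $\phi_W(x)=0$. Then $\mathbb E_x\int\chi_x\,\Delta_x\Phi$ is large.

In $\Delta_x\Phi(u)$, expand the factor $\Phi(u+\Sigma x)$ using the definition of $D*K$. Every other factor is independent of some $x_j$. By (6) and Hölder's inequality,
$$\mathbb E_{x^0,x^1}\int\Big|T\Big(\prod_\omega\mathcal C^{|\omega|}\chi_{x^\omega},\,\tilde G_1,\,\tilde G_2\Big)\Big|\,d|K|(y)$$
is large, where $\tilde G_i=\prod_\omega\mathcal C^{|\omega|}G_i(\cdot-y+\Sigma x^\omega)$ has order $A$. For $r=0$ this holds without using (6).

The first argument of $T$ is a piecewise character, with frequency $\sum_\omega(-1)^{|\omega|}\phi_W(x^\omega)$ on $W$. By Lemma 13, the $W$ on which this frequency exceeds $N^\varepsilon Q$ in modulus contribute negligibly. The rest of the support must therefore have large measure on average.

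Fix a suitable $x^1$ and write $x=x^0$. On a subset of $\mathcal G$ of large probability we obtain
$$\phi_W(x)=\theta_W(x)+O(N^\varepsilon Q).$$
Here $\theta_W=\sum_{j\le r}\theta_{W,j}$, and each $\theta_{W,j}$ is a function on $\mathbb R^r$ independent of $x_j$.

In (12), shift $u$ by $t\in[0,w']$ and average over $t$. Since $N^\varepsilon Qw'$ is negligible, we may replace $e(\phi_W(x)t)$ by $e(\theta_W(x)t)$. Hence
$$\mathbb E_x\sum_W\int_W\big|\mathbb E_t\,\Delta_x\Phi(u+t)\,e(\theta_W(x)t)\big|^2du$$
is large. If $r=0$, this is $U_{1,w'}(\Phi)$.

If $r\ge1$, expand the square with variables $t,t'$. Replace $x$ by $x+z$ with $z\in[0,w']^r$, at negligible cost. Apart from
$$(\Delta_{t-t'}\Phi)(u+t'+\Sigma x+\Sigma z),$$
every factor is independent of some $z_j$. Apply (6) in $z$ and integrate in $u$. This shows that $\mathbb E_{t,t'}U_{r,w'}(\Delta_{t-t'}\Phi)=U_{r+1,w'}(\Phi)$ is large. ∎

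### 4.6 Proof of Proposition 9

Let $\beta_*$ be the supremum of the $\beta$ for which H($\beta$) holds. By Lemma 11, $\beta_*>0$. Suppose $\beta_*\le A$. Take $\gamma,\beta$ from Lemma 12, and choose
$$\gamma<\gamma'<\gamma''<\beta_*<\beta_1<\beta.$$
We prove H($\beta_1$), which contradicts the definition of $\beta_*$.

Let $F=e(\xi\cdot)g$ be oscillating of width $\beta_1$, and put $\kappa=\kappa_{N^{-\gamma''}}$. The function $F*\kappa$ is oscillating of order $\gamma''$, so $T(F*\kappa)$ is negligible.

Let $L$ be the measure $e(\xi s)\,d\kappa_{N^{-\beta}}(s)$. Then $\|F-F*L\|_1$ is negligible, and $\Psi*L$ has width $\beta$ for every bounded $\Psi$. Put $K=L*(\delta_0-\kappa)$, where $\delta_0$ now denotes the Dirac mass, and let $\check K$ be the reflection of $K$. Up to a negligible error,
$$T(F)=T(F*K)=\int F\cdot(D*\check K).$$
It remains to show that $\|D*\check K\|_2$ is negligible. Now
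$$\|D*\check K\|_2^2=T(F_1),\qquad\text{where }F_1=\overline{D*\check K}*K.$$
The function $F_1$ has width $\beta$, and $\overline{F_1}$ has the form required in Lemma 14.

If $T(F_1)$ is large, then $U_{s,N^{-\gamma}}(F_1)$ is large for some $s\ge2$, by Lemma 12. Apply Lemma 14 $s-1$ times, with $2\varepsilon=(\gamma'-\gamma)/(s-1)$. All exponents involved are below $\beta_*$, so its hypothesis holds each time. We find that $\|F_1*\kappa_{N^{-\gamma'}}\|_2$ is large. This is impossible, because $(\delta_0-\kappa)*\kappa_{N^{-\gamma'}}$ has mass $O(N^{\gamma'-\gamma''})$. So H($\beta_1$) holds.

Hence $\beta_*>A$, and H($A$) holds. Finally take $K=\delta_0-\kappa_{N^{-\sigma}}$. The function $F=\overline{D*K}*\check K$ has order $A$ and is oscillating, with parameter $\min(\sigma,1)/2$. Therefore $\|D*K\|_2^2=T(F)$ is negligible. ∎

## 5. Proof of Theorem 3

For (a), let $f(m)=1_{\mathbb P}(m)\log m-1$ and $2/15<\theta<1/2$. For (b), let $f=\lambda$ and $0<\theta<1/2$. For fixed $B>1$ put
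$$\epsilon(Y)=\frac1Y\int_{Y/B}^{BY}\Big|Y^{-\theta}\int_x^{x+Y^\theta}f(\lfloor t\rfloor)\,dt\Big|\,dx.$$
In case (a), the theorem of Guth and Maynard [GM] on primes in almost all short intervals gives $\epsilon(Y)\ll(\log Y)^{-2}$. In case (b), Matomäki and Radziwiłł [MR] give $\epsilon(Y)=o(1)$.

Let $u=\log c$ range over a compact interval $J$ of length at most $1/4$ on which $c>1/(1-\theta)$. As $\theta$ varies, countably many such intervals cover the required range of $c$. Choose $\varepsilon>0$ such that $1+2\varepsilon<c(1-\theta)$ on $J$.

Let $G(v)=f(\lfloor X(v)\rfloor)$ within distance $1/8$ of $J$, and let $G=0$ on the rest of $\mathbb T$. By (2), for $u\in J$,
$$D_{G,G}(u)=\frac1N\sum_{n\in I}f(\lfloor n^c\rfloor)f(\lfloor(n+h)^c\rfloor).$$
The function $G/\log N$ has order $A$ for some $A$, and logarithmic factors do not affect negligibility. Put $\tau=N^{-1-2\varepsilon}$ and $G^\flat=G*\kappa_\tau$.

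*The high frequencies.* Let $D^\sharp=D_{G,G-G^\flat}$. For $|j|\le N$ and $|t|\le N^{A+1}$, the product $m(j,t)(1-\widehat{\kappa_\tau}(t))$ is negligible. Indeed, the second factor is $O(N^{-\varepsilon})$ if $|t|\le N^{1+\varepsilon}$, and Lemma 10 applies otherwise.

By (8), there is $\sigma\in(0,1/4)$ such that $\widehat{D^\sharp}(j)\ll N^{-\sigma}$ for $|j|\le N$. Since $\sum_j|\widehat{\kappa_{N^{-\sigma}}}(j)|^2=N^\sigma$, it follows that $\|D^\sharp*\kappa_{N^{-\sigma}}\|_2$ is negligible. By Proposition 9, so is $\|D^\sharp\|_2$.

*The low frequencies.* We have $|D_{G,G^\flat}|\le\|G\|_\infty D_{1,|G^\flat|}$. By Proposition 9, $D_{1,|G^\flat|}$ differs negligibly in $L^2$ from its convolution with $\kappa_{N^{-1/2}}$. The points $a(n+h)$ have spacing $\gg1/(N\log N)$, so that convolution at $u\in J$ is
$$\ll\log N\int_{|v-u|\le1/\log N}|G^\flat(v)|\,dv.\tag{13}$$
Substitute $x=X(v)$. Then $x\asymp Y=N^c$ and $dv=dx/(x\log x)$. Up to a negligible error, $G^\flat(v)$ is the mean of $f(\lfloor t\rfloor)$ over an interval ending at $x$ of length $\asymp\tau Y\log Y$. This length exceeds $Y^\theta$ by a power of $N$. Averaging over subintervals of length $Y^\theta$ bounds (13) by $O(\epsilon(Y))$ plus a negligible term.

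In both cases $\|G\|_\infty\,\epsilon(Y)=o(1)$. So, uniformly in $I$ and $u\in J$,
$$|D_{G,G}(u)|\le o(1)+\mathcal E_I(u),\qquad\|\mathcal E_I\|_2\ll N^{-\delta},$$
for some $\delta\in(0,1)$.

*Conclusion.* Let $I=(N,x]$, with $x$ in an equally spaced grid of about $N^{\delta/2}$ points. The set of $u$ for which some $\mathcal E_I(u)$ exceeds $N^{-\delta/2}$ has measure $O(N^{-\delta/2})$. This is summable over dyadic $N$. By Borel–Cantelli, for almost every $u\in J$,
$$\sum_{n\le x}f(\lfloor n^c\rfloor)f(\lfloor(n+h)^c\rfloor)=o(x).$$
This proves (b).

In case (a), Theorem 1 and the prime number theorem also give $\sum_{n\le x}f(\lfloor n^c\rfloor)=o(x)$ for almost every $c$. Hence
$$\sum_{n\le x}(1+f)(\lfloor n^c\rfloor)\,(1+f)(\lfloor(n+h)^c\rfloor)\sim x.$$
The nonzero terms correspond exactly to the prime pairs, and each is $(1+o(1))c^2\log^2n$. Partial summation proves (a). ∎

## 6. Proof of Theorem 4

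Let $f(m)=(-1)^{s_2(m)}$. Konieczny [K] proved that, for each $s$, the normalized Gowers $U^s$ norm of $f$ on $[0,2^k)$ is $O(2^{-\delta k})$ for some $\delta=\delta(s)>0$. Consequently, for $s\ge2$ and any interval $V\subset[0,\infty)$ of length at most $H$, where $H\ge2$,
$$\|f(\lfloor\cdot\rfloor)1_V\|_{U^s(\mathbb R)}^{2^s}\ll H^{s+1-\delta'}\tag{14}$$
for some $\delta'=\delta'(s)>0$. Indeed, up to bounded length, $V$ is a union of $O(\log H)$ blocks $[j2^k,(j+1)2^k)$. On each block, $f$ is $\pm$ a translate of $f|_{[0,2^k)}$. Moreover, the $U^s(\mathbb R)$ norm of a unit step function is at most the corresponding $U^s(\mathbb Z)$ norm, as one sees by fixing fractional parts and applying Gowers–Cauchy–Schwarz.

Fix distinct integers $h_1,\dots,h_r\ge0$, with $r\ge1$, and fix $c_0>1$. It suffices to prove
$$\sum_{n\le x}\prod_if(\lfloor(n+h_i)^c\rfloor)=o(x)$$
for almost every $c$ near $c_0$.

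Choose $0<\vartheta<\min(1/3,c_0-1)$ such that neither $c_0$ nor $c_0-1$ is an integer multiple of $\vartheta$. Put $d=\lfloor c_0/\vartheta\rfloor$ and $d'=\lfloor(c_0-1)/\vartheta\rfloor$, so that $d>d'\ge1$. Let $\gamma_1\le\gamma_2$ be the numbers $d\vartheta$ and $1+d'\vartheta$ in increasing order. Both lie in $(c_0-\vartheta,c_0)$. Choose
$$\gamma_2<\gamma<c_0<\beta<\gamma_1+\vartheta.$$
Let $J$ be a short closed interval centred at $\log c_0$ with $e^J\subset(\gamma,\beta)$. Put $G(v)=f(\lfloor X(v)\rfloor)1_J(v)$ and
$$D(u)=\frac1N\sum_{n\in I}\prod_iG(u+a(n+h_i)).$$
Both functions have order $\beta$. By the Borel–Cantelli argument of Section 5, it is enough to show that $\|D\|_2$ is negligible.

Suppose instead that $\int\overline D\cdot D$ is large. Expand the second factor and restrict $n$ to an interval of length at most $M=N^{1-\vartheta}$. Replace $a(n)$ by its Taylor polynomial of degree $d$, and $a(n+h_i)-a(n)$ by its Taylor polynomial of degree $d'$. The errors are $O(N^{-\gamma_1-\vartheta})$, which is harmless.

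Assign the zero polynomial to $\overline D$. By (3), all differences have leading coefficients of modulus $N^{-d\vartheta+o(1)}$ or $N^{-1-d'\vartheta+o(1)}$. Lemma 8, with a copy of $G$ as $g_0$, shows that $U_{s,N^{-\gamma}}(G)$ is large for some $s\ge2$. By (7), with $Q=\lceil N^\gamma\rceil$, there is $W\in\mathcal W_Q$ for which
$$Q^{s+1}\|G1_W\|_{U^s(\mathbb R)}^{2^s}$$
is large.

On $W\cap J$, the function $X$ differs from a tangent line by $O(N^{\beta-2\gamma})$. This is negligible, because $\beta-2\gamma<3\vartheta-c_0<0$. The slope of that line is $HQ$, where $H$ is at least a fixed positive power of $N$. Replacing $X$ by the line therefore changes $G$ on a negligible proportion of $W$.

After rescaling, $H^{-s-1}\|f(\lfloor\cdot\rfloor)1_V\|_{U^s(\mathbb R)}^{2^s}$ is large for an interval $V$ of length at most $H$. This contradicts (14). ∎
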